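\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\al}{\alpha}\newcommand{\lda}{\lambda}
\newcommand{\om}{\Omega}\newcommand{\pa}{\partial}
\newcommand{\va}{\varepsilon}\newcommand{\ud}{\mathrm{d}}
\newcommand{\be}{\begin{equation}}\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}

\title{\textbf{The sharp Sobolev trace inequality determines the regularity and the mean curvature of the boundary}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a smooth domain, the Sobolev trace inequality holds with the best constant of the half-space, up to a boundary remainder. We determine all sets of finite perimeter, in every dimension $n\ge3$, for which it holds on both sides of the boundary. An $L^2$ remainder is possible exactly when the boundary is an embedded $C^1$ hypersurface of bounded mean curvature. The $L^p$ remainders, $p>2$, characterize $C^{1,\gamma}$ domains, and asymptotic sharpness at small scales characterizes vanishing chord-arc domains. Without a remainder, the set is a half-space. No flatness or topological assumption is made, and singularities occur in no dimension.
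\end{abstract}

\section{Introduction}

Let $n\ge3$ and $q=\frac{2(n-1)}{n-2}$. Escobar \cite{E88} and Beckner \cite{Be} proved that
\be\label{eq:half}
\|u\|^2_{L^q(\pa\R^n_+)}\le S\int_{\R^n_+}|\nabla u|^2\,\ud x\qquad\forall\,u\in\mathcal D^{1,2}(\R^n_+),
\ee
where $S=\frac{2}{n-2}|\mathbb S^{n-1}|^{-1/(n-1)}$. Equality holds for $U(x)=|x+e_n|^{2-n}$.

The same constant works on every bounded smooth domain if a boundary term is added:
\be\label{eq:LZ}
\|u\|^2_{L^q(\pa\om)}\le S\int_\om|\nabla u|^2\,\ud x+A\|u\|^2_{L^2(\pa\om)}.
\ee
This is due to Adimurthi--Yadava \cite{AY} for $n\ge5$, and to Li--Zhu \cite{LZ} for compact Riemannian manifolds of any dimension $n\ge3$. For $n\ge5$, Jin--Xiong \cite{JX} identified the leading part of the remainder. They proved, also on compact manifolds, that
\be\label{eq:JX}
\|u\|^2_{L^q(\pa\om)}\le S\Big(\int_\om|\nabla u|^2+\frac{n-2}{2}\int_{\pa\om}hu^2\Big)+A\|u\|^2_{L^{q'}(\pa\om)},
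\ee
where $q'=\frac{2(n-1)}{n}$ and $h$ is the mean curvature.

These results take the smoothness of the boundary as given. They do not say how much of it is needed, nor whether the mean curvature is all that the remainder detects. We answer both questions when the inequality is required on the two sides of the boundary.

Let $\om\subset\R^n$ be a set of locally finite perimeter, with perimeter measure $\sigma$ and outer normal $\nu$. We identify sets which differ by a null set, and always assume that $\Sigma=\operatorname{spt}\sigma$ is nonempty. Put $\om^+=\om$, $\om^-=\R^n\setminus\om$ and $\|u\|_p=\|u\|_{L^p(\sigma)}$. For $2\le p<q$ and $A\ge0$ we consider the pair of inequalities
\be\label{eq:T}
\|u\|_q^2\le S\int_{\om^\pm}|\nabla u|^2\,\ud x+A\|u\|_p^2\qquad\forall\,u\in C^1_c(\R^n).
\ee
The scaling exponent of the remainder is
\[
\gamma=\frac{2(n-1)}{p}-(n-2)\in(0,1].
\]
For an open set $O$, let $S(\om,O)$ be the least constant such that $\|u\|_q^2\le S(\om,O)\int_{\om^\pm}|\nabla u|^2$ for both signs and all $u\in C^1_c(O)$.

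Domains need not be connected. A $C^1$ domain has \emph{bounded mean curvature} if there is $h\in L^\infty(\sigma)$ such that
\be\label{eq:h}
\int\operatorname{div}_\Sigma X\,\ud\sigma=(n-1)\int h\,X\cdot\nu\,\ud\sigma\qquad\forall\,X\in C^1_c(\R^n;\R^n).
\ee
We call $\om$ a \emph{vanishing chord-arc domain} if, whenever $x_k\in\Sigma$ and $r_k\to0$, a subsequence of $(\om-x_k)/r_k$ converges in $L^1_{loc}$ to a half-space with $0$ on its boundary, and the perimeter measures converge weakly to that of the half-space. This is the blow-up form of the notion of Kenig--Toro \cite{KT03}: the boundary is Ahlfors regular and Reifenberg flat with vanishing constant, and $\nu\in VMO$.

\begin{thm}\label{thm:main}
Let $\om\subset\R^n$, $n\ge3$, be a bounded set of finite perimeter.
\begin{itemize}
\item[(i)] For $p=2$, \eqref{eq:T} holds for some $A$ if and only if $\om$ is a $C^1$ domain with bounded mean curvature. In that case $|h|\le\frac{2A}{(n-2)S}$.
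\item[(ii)] For $2<p<q$, \eqref{eq:T} holds for some $A$ if and only if $\om$ is a $C^{1,\gamma}$ domain.
\item[(iii)] $\lim_{r\to0}\sup_{x\in\Sigma}S(\om,B_r(x))\le S$ if and only if $\om$ is a vanishing chord-arc domain.
\end{itemize}
\end{thm}

The bound on $h$ in (i) is attained by balls. The ``only if'' statements rest on the following rigidity theorem and a priori estimate. Throughout, $\theta=\gamma$ if $p>2$, and $\theta=3/4$ if $p=2$.

\begin{thm}\label{thm:rigid}
Let $\om\subset\R^n$, $n\ge3$, have locally finite perimeter and satisfy \eqref{eq:T}.
\begin{itemize}
\item[(i)] If $A=0$, then $\om$ is a half-space.
\item[(ii)] If $A>0$, put $r=cA^{-1/\gamma}$. In each ball $B_r(x)$, $x\in\Sigma$, the set $\om$ is the region above a $C^{1,\theta}$ graph, and $|\nu(y)-\nu(z)|\le C(|y-z|/r)^\theta$. The positive constants $c,C$ depend only on $n,p$.
\end{itemize}
\end{thm}

On Riemannian manifolds we also obtain a converse of \eqref{eq:JX}.

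\begin{thm}\label{thm:riem}
Theorem \ref{thm:main} holds for sets of finite perimeter in a closed connected smooth Riemannian manifold $(M,g)$ of dimension $n\ge3$. Moreover, let $n\ge5$ and $\bar h\in C^\infty(M)$. Then the inequalities
\be\label{eq:JX2}
\|u\|_q^2\le S\Big(\int_{\om^\pm}|\nabla_gu|^2\,\ud v_g\pm\frac{n-2}{2}\int\bar hu^2\,\ud\sigma\Big)+A\|u\|^2_{q'}\qquad\forall\,u\in C^1(M)
\ee
hold for some $A$ if and only if $\om$ is a smooth domain whose boundary has mean curvature $\bar h$.
\end{thm}

In particular, \eqref{eq:JX2} with $\bar h=0$ characterizes the boundaries which are smooth embedded minimal hypersurfaces. Both sides are needed in these theorems: the union of two externally tangent balls satisfies \eqref{eq:LZ}. We do not characterize the sets which satisfy the one-sided inequality alone.

Sharp Sobolev inequalities are known to force rigidity within classes of smooth objects; see Ledoux \cite{Le} for manifolds with nonnegative Ricci curvature, and Maggi--Neumayer--Tomasetti \cite{MNT} for Euclidean domains. The geometry of rough sets supporting an $L^1$ trace inequality is studied by Su--Wang--Zhang \cite{SWZ}. Our results are closer in form to the characterizations of boundary regularity by harmonic measure due to Kenig--Toro \cite{KT03,KT06} and Engelstein \cite{En}. In the two-phase problem for harmonic measure, as in the theory of perimeter minimizers, singular cones exist and regularity needs a flatness assumption. Theorem \ref{thm:rigid} shows that there are no such cones here. For instance, \eqref{eq:T} fails for the Simons cone.

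The proof tests \eqref{eq:T} with the bubble $U$ on one side and with its reflection on the other. The sum of the two inequalities is a Caccioppoli inequality for $\Sigma$, and each of them separately is a one-sided approximate harmonicity statement. These replace minimality in De Giorgi's excess decay argument (see \cite{Ma}). Since $U$ has a long tail, we control many scales at once, as in Caffarelli--Roquejoffre--Savin \cite{CRS}. For rigidity we use two-sided versions of the test functions of Escobar \cite{E92} and Marques \cite{Mar} at a nonumbilic point, and then a Green function argument in the spirit of Schoen \cite{Sc}. The converse implications use a Bianchi--Egnell type inequality \cite{CFW} and concentration-compactness \cite{Li}.

\section{Preliminaries}

We write $x=(x',x_n)$, $\bar x=(x',-x_n)$, and $B'_\rho$ for balls of $\R^{n-1}$ centered at $0$. Standard facts on sets of finite perimeter can be found in \cite{Ma}. The number $S(\om,O)$ is invariant under dilations. If $\om$ satisfies \eqref{eq:T} with the constant $A$, then $(\om-x)/\lda$ satisfies it with the constant $A\lda^\gamma$.

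\begin{lem}\label{lem:dens}
If $S(\om,B_{2r}(x))\le2S$, then $\sigma(B_r(x))\le Cr^{n-1}$. If in addition $x\in\Sigma$, then $|\om^\pm\cap B_r(x)|\ge cr^n$.
\end{lem}

\begin{proof}
When $B_{2\rho}(y)\subset B_{2r}(x)$, a cut-off function gives
\[
\sigma(B_\rho(y))^{\frac{n-2}{n-1}}\le C\rho^{-2}\min_\pm|\om^\pm\cap B_{2\rho}(y)|.
\]
This proves the first bound. If $x\in\Sigma$, take $y\in B_{r/2}(x)$ in the reduced boundary and put $\Theta(\rho)=\rho^{-n}\min_\pm|\om^\pm\cap B_\rho(y)|$. The relative isoperimetric inequality yields $\Theta(\rho)\le C\Theta(2\rho)^{n/(n-2)}$ for $\rho\le r/4$. If $\Theta(r/2)$ were small, then $\Theta(2^{-j}r)\to0$. This is impossible at a point of density $1/2$.
\end{proof}

\begin{lem}\label{lem:loc}
If \eqref{eq:T} holds with $A\le1$, then $S(\om,B_r(x))\le(1+Cr^\gamma)S$ for all $x$ and all $r\le r_0$, where $r_0,C$ depend only on $n,p$.
\end{lem}

\begin{proof}
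If $u$ is supported in a ball $B$, H\"older's inequality gives
\be\label{eq:holder}
\|u\|_p^2\le\sigma(B)^{\gamma/(n-1)}\|u\|_q^2 .
\ee
Let $\delta=2^{-(n-1)/\gamma}$ and $\rho(x)=\sup\{r\le1:\sigma(B_r(x))\le\delta\}$. The function $\rho$ is positive and $1$-Lipschitz. By \eqref{eq:holder} and Lemma \ref{lem:dens}, $\sigma(B_r(x))\le Cr^{n-1}$ for $r\le\rho(x)/2$. In view of \eqref{eq:holder}, it remains to bound $\rho$ from below.

Suppose $\rho(x_0)<1$. There is $x$ with $\rho(x)\le\rho(x_0)$ and $\rho\ge\rho(x)/2$ on $B_{2\rho(x)}(x)$. Otherwise we would construct a Cauchy sequence along which $\rho\to0$. Covering this ball by boundedly many balls of radius $\rho(x)/4$, we get $\delta\le\sigma(B_{2\rho(x)}(x))\le C\rho(x)^{n-1}\le C\rho(x_0)^{n-1}$.
\end{proof}

\begin{lem}\label{lem:cpt}
Suppose $0\in\Sigma_k$ and $\limsup_kS(\om_k,B_R)\le S$ for every $R$. Then a subsequence of $\om_k$ converges in $L^1_{loc}$ to a set $\om$ which satisfies \eqref{eq:T} with $A=0$. Every limit of points $x_k\in\Sigma_k$ belongs to $\Sigma$.
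\end{lem}

\begin{proof}
The upper bound in Lemma \ref{lem:dens} gives compactness, and the lower bound gives the last assertion. The inequality passes to the limit because $\int|u|^q\,\ud\sigma\le\liminf\int|u|^q\,\ud\sigma_k$.
\end{proof}

We now test with the bubble. Put $D=1+|x'|^2$ and
\[
N_0=\int_{\R^{n-1}}D^{1-n},\qquad E_0=\int_{\R^n_+}|\nabla U|^2=(n-2)N_0,\qquad\mbox{so that}\quad N_0^{2/q}=SE_0 .
\]
Define
\[
K(x')=\frac{|x'|^2-1}{(1+|x'|^2)^n}=\frac{\Delta'(D^{2-n})}{2(n-1)(n-2)},\qquad \chi=1_{\R^n_+}-1_\om .
\]
Note that $x_n\chi\ge0$. Fix a smooth radial function $0\le\eta\le1$, supported in $B_1$ and equal to $1$ on $B_{1/2}$. For $R\ge4$ let $u^+(x)=\eta(x/R)U(x)$ and $u^-(x)=u^+(\bar x)$. We shall assume that
\be\label{eq:cone}
\chi=0\quad\mbox{a.e. in }B_R\cap\{4|x_n|>1+|x'|\}.
\ee
Then $B_{1/2}(\mp e_n)$ does not meet $\om^\pm$. So $u^\pm$ can be modified near its pole and used as a test function for $\om^\pm$.

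\begin{lem}\label{lem:basic}
Assume \eqref{eq:cone}, and suppose $\|u^\pm\|_q^2\le S\int_{\om^\pm}|\nabla u^\pm|^2+\delta^\pm$ with $|\delta^\pm|\le1$. Then
\[
\frac1{n-1}\int(u^\pm)^q(1+\nu_n)\,\ud\sigma\pm\int_{B_R}\chi(x)K(x')\,\ud x\le\frac{\delta^\pm}{(n-2)^2S}+C\big(Q+|\delta^\pm|^2+R^{2-n}\big),
\]
where $Q=\int_{B_R}x_n\chi\,(1+|x|)^{1-2n}\,\ud x$.
\end{lem}

\begin{proof}
The lower sign follows from the upper one applied to the reflection of $\om^-$. So we drop the superscripts. Let $E=\int_\om|\nabla u|^2$, $N=\|u\|_q^q$ and $T=\int u^q(1+\nu_n)\,\ud\sigma$. The divergence theorem gives $N=T-\int_\om\pa_n(u^q)$. Hence
\begin{align*}
E&=E_0-(n-2)^2\int_{B_R}\chi\,|x+e_n|^{2-2n}+O(R^{2-n}),\\
N&=N_0+T-2(n-1)\int_{B_R}\chi\,(1+x_n)|x+e_n|^{-2n}+O(R^{1-n}).
\end{align*}
On the support of $\chi$ in $B_R$, the quantities $|x+e_n|$, $1+|x|$ and $1+|x'|$ are comparable. On each vertical segment we have
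\be\label{eq:line}
\Big(\int|\chi|\,\ud x_n\Big)^2\le4\int x_n\chi\,\ud x_n .
\ee
Since $(1+|x'|)^{3-2n}$ is integrable on $\R^{n-1}$, the Cauchy--Schwarz inequality gives $(E-E_0)^2\le C(Q+R^{2-n})$. Also $E\le C$. The hypothesis reads $N/N_0\le\big((E+\delta/S)/E_0\big)^{q/2}$, so by Taylor's formula
\[
N-N_0\le\frac{n-1}{(n-2)^2}\Big(E-E_0+\frac\delta S\Big)+C(Q+\delta^2+R^{2-n}).
\]
Inserting the two expansions, we obtain the assertion with $(|x|^2-1)|x+e_n|^{-2n}$ in place of $K(x')$. On the support of $\chi$ these kernels differ by at most $C|x_n|(1+|x|)^{1-2n}$.
\end{proof}

\begin{lem}\label{lem:liou}
Let $f\in L^1_{loc}(\R^{n-1})$ satisfy $\int_{B'_\rho}|f|\le C\rho^{n+\al}$ for all $\rho\ge1$, with $0\le\al<1$. If
\be\label{eq:lin}
\int_{\R^{n-1}}f(y+\mu x')K(x')\,\ud x'=0\qquad\forall\,y\in\R^{n-1},\ \mu>0,
\ee
then $f$ is affine.
\end{lem}

\begin{proof}
By mollification we may assume that $f$ is smooth. Since $K$ annihilates affine functions, we may subtract the first order Taylor polynomial of $f$ at $y$. The region $|x'|>1/\mu$ contributes $O(\mu^{n-1})$. Thus, as $\mu\to0$,
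\[
\frac{\mu^2\Delta f(y)}{2(n-1)}\int_{B'_{1/\mu}}|x'|^2K=\begin{cases}O(\mu^2),&n=3,\\ o(\mu^2),&n\ge4.\end{cases}
\]
The integral on the left diverges if $n=3$. It converges to $\frac1{n-2}\int D^{2-n}>0$ if $n\ge4$. So $f$ is harmonic, and its growth is subquadratic.
\end{proof}

\section{Regularity estimates and proof of Theorem \ref{thm:rigid}}

Put $\al=\gamma/4$. The first proposition is an $\va$-regularity theorem. The second one improves the H\"older exponent and identifies the mean curvature.

\begin{prop}\label{prop:eps}
There are $\va,c,C>0$, depending only on $n,\gamma$, with the following property. Suppose that $0\in\Sigma$, that $|(\om\triangle\R^n_+)\cap B_4|\le\va$, and that
\be\label{eq:almost}
S(\om,B_r(x))\le(1+r^\gamma/4)S\qquad\mbox{whenever }B_r(x)\subset B_4 .
\ee
Then, after a rotation, $\om$ coincides in $B_c$ with $\{x_n>\phi(x')\}$, where $\phi(0)=|\nabla\phi(0)|=0$ and $[\nabla\phi]_{C^\al}\le C$.
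\end{prop}

\begin{prop}\label{prop:sharp}
Suppose that $\om$ coincides in $B_1$ with $\{x_n>\phi(x')\}$, where $\phi(0)=0$, $|\nabla\phi|\le\frac1{20}$ and $[\nabla\phi]_{C^\al}\le1$. Suppose that \eqref{eq:T} holds on $\om^\pm$ for $u\in C_c^1(B_1)$, with a constant $A^\pm\in[-1,1]$ in place of $A$. Then $[\nu]_{C^\theta(\Sigma\cap B_{1/2})}\le C(n,p)$. If $p=2$, then \eqref{eq:h} holds for $X$ supported in $B_{1/8}$, with
\be\label{eq:hbound}
-A^-\le\tfrac{(n-2)S}{2}\,h\le A^+ .
\ee
\end{prop}

Their proofs are given in Sections \ref{sec:eps} and \ref{sec:sharp}. We first derive the theorem from them.

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $A=0$. At a point of the reduced boundary, the blow-ups of $\om$ converge to a half-space. By Proposition \ref{prop:eps}, and then Proposition \ref{prop:sharp} with $p=2$ and $A^\pm=0$, near this point $\Sigma$ is the graph of a $C^{1,3/4}$ weak solution of the minimal surface equation. So it is a smooth connected minimal hypersurface $\Sigma_0$ there.

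Fix $z\in\Sigma_0$ and choose coordinates with $z=0$, $\nu(z)=-e_n$. In a cylinder $Z=\{|x'|,|x_n|<c/\mu\}$, the set $\om_\mu=\om/\mu$ is the epigraph of a function $\phi_\mu$ with $|\nabla\phi_\mu|\le1/8$ and
\[
\phi_\mu=\mu P+O(\mu^2|x'|^3),\qquad\nabla\phi_\mu=\mu\nabla P+O(\mu^2|x'|^2).
\]
Here $P(x')$ is a harmonic quadratic form. Let $W=P(x')|x+e_n|^{-n}$. For fixed $t\in\R$ put
\[
v^+(x)=(U+t\mu W)(x),\qquad v^-(x)=(U-t\mu W)(\bar x).
\]
Let $E^\pm$ be the Dirichlet energy of $v^\pm$ on $\om_\mu^\pm$, let $N^\pm=\int|v^\pm|^q\,\ud\sigma_\mu$, and let $J^\pm=E^\pm-S^{-1}(N^\pm)^{2/q}$. By cutting off at infinity and using Fatou's lemma, $J^\pm\ge0$.

\smallskip
\emph{Step 1. If $n\ge4$, then $\Sigma_0$ is flat.} Put
\[
I=\int_{\R^{n-1}}P^2D^{-n},\qquad I'=\int_{\R^{n-1}}P^2D^{-n-1}=\frac{n-3}{2n}I .
\]
The function $W$ is homogeneous of degree $2-n$ about $-e_n$, and direct computation gives
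\[
\nabla U\cdot\nabla W=(n-2)^2P|x+e_n|^{-2n},\qquad\Delta W=-2nP|x+e_n|^{-n-2}.
\]
Integrating by parts, we find $\int_{\R^n_+}|\nabla W|^2=nI'+\frac{2n}{n-2}I'=\frac{n^2}{n-2}I'$.

Let $F_\pm=|\nabla(U\pm t\mu W)|^2$ and $\chi=1_{\R^n_+}-1_{\om_\mu}$. Then
\[
E^++E^-=\int_{\R^n_+}(F_++F_-)-\int\chi(x)\big(F_+(x)-F_-(\bar x)\big)\,\ud x .
\]
On the support of $\chi$ we have $|F_+(x)-F_-(\bar x)|\le C|x_n|(1+|x|)^{-2n}+C\mu(1+|x|)^{2-2n}$. So the complement of $Z$ contributes $O(\mu^{n-1})$, and the integral over a vertical segment of $Z$ is bounded by $C\mu^2D^{2-n}$. The latter function is integrable for $n\ge4$. For fixed $x'$ and $x_n=O(\mu)$,
\[
F_+(x)-F_-(\bar x)=4(n-2)^2\big(t\mu P-(n-1)x_n\big)D^{-n}+O(\mu^2).
\]
By dominated convergence,
\be\label{eq:E2}
\frac{E^++E^-}{2}=E_0+\mu^2\Big(\frac{n^2t^2}{n-2}I'+(n-2)^2(n-1-2t)I\Big)+o(\mu^2).
\ee

To bound $N^\pm$ from below, we discard the part of the boundary outside $Z$:
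\[
N^\pm\ge\int_{B'_{c/\mu}}(D\pm2\phi_\mu+\phi_\mu^2)^{1-n}\Big(1\pm\frac{t\mu P}{D\pm2\phi_\mu+\phi_\mu^2}\Big)^q\sqrt{1+|\nabla\phi_\mu|^2}\,\ud x'.
\]
We expand the integrand in $(\phi_\mu,t\mu,\nabla\phi_\mu)$. The first order terms give $\pm L$, where $L=\int_{B'_{c/\mu}}(qt\mu P-2(n-1)\phi_\mu)D^{-n}$. Since $P$ has mean zero on spheres, $L=O(\mu^2)$. The Taylor remainder is again bounded by $C\mu^2D^{2-n}$. Hence $N^\pm\ge N_0\pm L+\mu^2N_2+o(\mu^2)$, where
\[
N_2=\frac12\int|\nabla P|^2D^{1-n}-(n-1)I+2n(n-1)I'-2nqtI'+\frac{q(q-1)}2t^2I'.
\]
The first integral term equals $2(n-1)I$ by integration by parts, so the first three terms add up to $(n-1)(n-2)I$. The derivative of $S^{-1}N^{2/q}$ at $N_0$ is $(n-2)^2/(n-1)$. Combining this with \eqref{eq:E2}, we get
\[
0\le\frac{J^++J^-}2\le\mu^2I\Big(\frac{n-3}{n-2}t^2-2(n-2)t+(n-2)^2\Big)+o(\mu^2).
\]
For $t=n-2$ the bracket equals $-(n-2)$. Therefore $P=0$. As $z$ was arbitrary, $\Sigma_0$ is flat.

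\smallskip
\emph{Step 2. For all $n\ge3$, $\Sigma$ lies in a hyperplane.} Take $t=0$. If $n\ge4$, then $\phi_\mu=0$ and the above estimates give $J^++J^-\le C\mu^{n-1}$. If $n=3$, they give
\[
J^++J^-\le C\mu^2+C\mu^2\int_{B'_{c/\mu}}D^{-1}\le C\mu^2\log(1/\mu).
\]
In both cases $J^+=o(\mu^{n-2})$.

We return to the original scale, where $v^+$ corresponds to $\mu^{(n-2)/2}|x+\mu e_n|^{2-n}$. Add $\mu^{(n-2)/2}w$ to this function, with $w\in C^1_c(\R^n\setminus\{0\})$. This changes $N^+$ by $O(\mu^{n-1})$. Apply \eqref{eq:T} on $\om$, divide by $\mu^{n-2}$ and let $\mu\to0$:
\[
2\int_\om\nabla|x|^{2-n}\cdot\nabla w+\int_\om|\nabla w|^2\ge0 .
\]
Replacing $w$ by small multiples of either sign, we see that the first integral vanishes. By the divergence theorem, $(x-z)\cdot\nu(x)=0$ for $\sigma$-a.e.\ $x$.

Apply this to $n$ affinely independent points $z\in\Sigma_0$, and let $\Pi$ be the hyperplane which they span. For $\sigma$-a.e.\ $x$, the vector $\nu(x)$ is normal to $\Pi$, and then $x\in\Pi$. So $1_\om$ is constant on each side of $\Pi$. This proves (i).

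\smallskip
\emph{Step 3.} For (ii) we may assume $A=1$. There is $r_*=r_*(n,p)>0$ such that, for every $x\in\Sigma$, a rotation of $(\om-x)/r_*$ satisfies the hypotheses of Proposition \ref{prop:eps}. Indeed, \eqref{eq:almost} follows from Lemma \ref{lem:loc}. If closeness to a half-space failed along a sequence of sets, points and radii tending to zero, Lemma \ref{lem:cpt} would contradict (i). After a further fixed dilation, Proposition \ref{prop:sharp} applies and gives (ii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:eps}}\label{sec:eps}

For a half-space $H$, let $\ell_H$ be the signed distance to $\pa H$, positive in $H$. For $x\in\Sigma\cap B_1$ and $r\le1$ define
\[
\mathcal E(H,x,r)=r^{-n-1}\int_{(\om\triangle H)\cap B_r(x)}|\ell_H|,\qquad\beta(x,r)^2=\inf_H\mathcal E(H,x,r).
\]
Suppose $\mathcal E(H,x,r)\le e^2$ with $e$ small. We shall use three facts.
\begin{itemize}
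\item[(a)] $\om$ coincides with $H$ in $B_{r/2}(x)\cap\{|\ell_H|>Ce^{2/(n+1)}r\}$.
\item[(b)] If also $\mathcal E(H',x,r)\le e^2$, then $|\ell_H-\ell_{H'}|\le Cer$ in $B_r(x)$.
\item[(c)] If $|\ell_H-\ell_{H'}|\le er$ in $B_r(x)$, then $\mathcal E(H',x,r)\le Ce^2$.
\end{itemize}
For (a), let $y\in\Sigma\cap B_{r/2}(x)$ and $\rho=\min\{|\ell_H(y)|/2,r/4\}$. Lemma \ref{lem:dens} in $B_\rho(y)$ gives $c\rho^{n+1}\le e^2r^{n+1}$. So $\Sigma\cap B_{r/2}(x)$, including $x$, lies in the stated slab. On each of the two remaining caps $1_\om$ is constant, and it equals $1_H$ because $e$ is small. For (b), both hyperplanes pass close to $x$, and so
\[
cr^{n-1}\sup_{B_r(x)}|\ell_H-\ell_{H'}|^2\le\int_{(H\triangle H')\cap B_r(x)}\min\{|\ell_H|,|\ell_{H'}|\}\le2e^2r^{n+1}.
\]
For (c), integrate separately over $\{|\ell_{H'}|\le2er\}$ and its complement.

\smallskip
\noindent\textbf{Claim.} \emph{There is $r_1=r_1(n,\gamma)>0$ such that the following holds under \eqref{eq:almost}. If $r\le r_1$ and $\beta(x,\rho)\le\rho^\al$ for all $\rho\in[r,1]$, then the same is true for all $\rho\in[r/2,1]$.}
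\smallskip

Suppose this fails for sets $\om_k$, points $x_k$ and radii $r_k\to0$. Put $\va_k=r_k^\al$. Since $\beta(x,\rho)\le C\beta(x,r)$ for $\rho\in[r/2,r]$, we reach a contradiction once we show $\beta(x_k,r_k)=o(\va_k)$.

Dilate by $1/r_k$, keeping the same names. Choose coordinates in which $\mathcal E(\R^n_+,x_k,1)\le2\va_k^2$ and $x_k$ lies on the $x_n$-axis. By (a), $x_k\to0$. Comparing nearly optimal half-spaces at consecutive dyadic scales by (b), and then using (c), we obtain
\be\label{eq:growth}
\int_{B_\rho}x_n\chi_k\le C\va_k^2\rho^{n+1+2\al},\qquad\int_{B_\rho}|\chi_k|\le C\va_k\rho^{n+\al}\qquad(1\le\rho\le r_k^{-2/3}).
\ee
The second bound follows from the first by \eqref{eq:line}. In this range $\va_k\rho^\al\to0$ uniformly. By (a),
\be\label{eq:slab}
|x_n|\le o(1)(1+|x|)\quad\mbox{on }\operatorname{spt}\chi_k\cap B_{r_k^{-2/3}/4}.
\ee

Fix $y\in\R^{n-1}$ and $\mu>0$, and apply Lemma \ref{lem:basic} to $(\om_k-(y,0))/\mu$ with $R=r_k^{-1/2}$. Condition \eqref{eq:cone} holds for large $k$ by \eqref{eq:slab}. In the original scale, the test functions are supported in a ball of radius $\mu r_k^{1/2}$. So \eqref{eq:almost} allows $\delta^\pm=O(r_k^{\gamma/2})=O(\va_k^2)$. Also $R^{2-n}\le\va_k^2$. Finally, by \eqref{eq:growth}, $Q\le C\va_k^2\sum_{j\ge0}2^{j(2+2\al-n)}=O(\va_k^2)$. The two inequalities of the lemma, and their sum, now give
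\be\label{eq:cacc}
\int_{B_{\mu R}(y,0)}\chi_k(x)K\Big(\frac{x'-y}\mu\Big)\ud x=O(\va_k^2),\qquad\int_{B_\rho}(1+\nu_n)\,\ud\sigma_k\le C_\rho\va_k^2
\ee
for each fixed $\rho$.

Define
\[
f_k(x')=\int_{-1}^1\chi_k\,\ud x_n,\qquad g_k(x')=\int_{-1}^1x_n\chi_k\,\ud x_n\ge\frac14f_k^2 .
\]
We work in a fixed cylinder $B'_\rho\times(-1,1)$, in which $|x_n|=o(1)$ on $\Sigma_k$. By the divergence theorem,
\[
\int x_n^2\,\ud\sigma_k=\int x_n^2(1+\nu_n)\,\ud\sigma_k+2\int g_k\le C_\rho\va_k^2 .
\]
Since $|\nu'|^2\le2(1+\nu_n)$, it follows that
\[
|Df_k|(B'_\rho)\le\int|\nu'|\,\ud\sigma_k\le C_\rho\va_k,\qquad|Dg_k|(B'_\rho)\le\int|x_n||\nu'|\,\ud\sigma_k\le C_\rho\va_k^2 .
\]
So a subsequence of $f_k/\va_k$ converges in $L^1_{loc}$ to some $f$. By the Sobolev inequality, $g_k/\va_k^2$ is bounded in $L_{loc}^{(n-1)/(n-2)}$. Hence the convergence holds in $L^2_{loc}$.

By \eqref{eq:growth}, the region $|x|>\rho$ contributes $O(\va_k\rho^{\al+2-n})$ to the first integral in \eqref{eq:cacc}. Dividing by $\va_k$, and letting first $k$ and then $\rho$ tend to infinity, we find that $f$ satisfies \eqref{eq:lin}. By Lemma \ref{lem:liou}, $f$ is affine.

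Call $x'\in B'_2$ bad if the slice of $\om_k$ in $\{x'\}\times(-1,1)$ is not the interval $(f_k(x'),1)$. Almost every bad slice contains a point where the upward line leaves $\om_k$. So the bad set has measure at most $\int(\nu_n)_+\,\ud\sigma_k\le C\va_k^2$. Take $H_k=\{x_n>\va_kf(x')\}$. By \eqref{eq:slab}, each bad slice contributes $o(1)$ to $\int_{\om_k\triangle H_k}|\ell_{H_k}|$ in $B_2$. Hence
\[
\mathcal E(H_k,x_k,1)\le\frac12\int_{B_2'}(f_k-\va_kf)^2+o(\va_k^2)=o(\va_k^2).
\]
The claim is proved.

\smallskip
If $\va$ is small, then $\beta(x,\rho)\le\rho^\al$ for $x\in\Sigma\cap B_1$ and $\rho\in[r_1,1]$. By the claim this holds for all $\rho\le1$. By (b) and (c), nearly optimal half-spaces converge as $\rho\to0$ to a half-space $H_x$ with $\mathcal E(H_x,x,\rho)\le C\rho^{2\al}$. By (a), $x\in\pa H_x$. Applying (b) to $H_x$ and $H_y$ in $B_{|x-y|}(y)$, we get, for nearby points $x,y\in\Sigma\cap B_1$,
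\be\label{eq:whit}
|\ell_{H_x}(y)|\le C|x-y|^{1+\al},\qquad|\nabla\ell_{H_x}-\nabla\ell_{H_y}|\le C|x-y|^\al .
\ee
Rotate so that $H_0=\R^n_+$, and consider a small cylinder $B'_c\times(-c,c)$. By \eqref{eq:whit}, each vertical segment meets $\Sigma$ at most once. By (a), a neighborhood of the top lies in $\om$ and a neighborhood of the bottom in $\om^-$, so each vertical segment meets $\Sigma$. Thus $\om$ is an epigraph there, and \eqref{eq:whit} is the $C^{1,\al}$ estimate. \qed

\subsection{Proof of Proposition \ref{prop:sharp}}\label{sec:sharp}

\emph{Step 1. The H\"older estimate.} We use a blow-up argument of the type introduced by Simon \cite{Si}. For $s>0$ put $w_s(t)=\max\{t^\theta,st^\al\}$, and let $d_x=1-|x|$. The number
\[
\Lambda_s=\sup\Big\{\frac{|\nu(x)-\nu(y)|}{w_s(|x-y|/d_x)}:\ x,y\in\Sigma\cap B_1,\ 0<|x-y|\le d_x/2\Big\}
\]
is finite. It suffices to bound it independently of $s$ and $\om$.

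Suppose that $\Lambda_{s_k}\to\infty$ for some $s_k$ and $\om_k$. Choose pairs $x_k,y_k$ which attain half of the supremum. Put
\[
\va_k=|\nu(x_k)-\nu(y_k)|,\qquad t_k=|x_k-y_k|/d_{x_k}.
\]
Then $t_k^\theta=o(\va_k)$ and $\va_k\le t_k^\al\to0$. Move $x_k$ to $0$, rotate $\nu(x_k)$ to $-e_n$, and dilate by $|x_k-y_k|^{-1}$. Over $B'_{1/(10t_k)}$ the boundary becomes the graph of a function $\phi_k$, with $\phi_k(0)=|\nabla\phi_k(0)|=0$ and $|\nabla\phi_k|\le1/8$. Since $w_s(\tau t)\le w_s(t)\max\{\tau^\theta,\tau^\al\}$,
\[
|\nabla\phi_k(a)-\nabla\phi_k(b)|\le C\va_k\max\{|a-b|^\theta,|a-b|^\al\}.
\]
So a subsequence of $\phi_k/\va_k$ converges in $C^1_{loc}$ to a function $f$ with $|f|\le C(1+|x'|)^{1+\theta}$. By the choice of $\va_k$, $f$ is not affine.

Apply Lemma \ref{lem:basic} at the center $(y,0)$ and scale $\mu$, with $R=1/(20\mu t_k)$. The norms $\|u^\pm\|_p^2$ are bounded, except when $n=3$ and $p=2$, where they are $O(\log R)$. In all cases $|\delta^\pm|+R^{2-n}\le Ct_k^\theta=o(\va_k)$. Moreover, $\phi_k^2/\va_k$ tends to zero pointwise and is at most $C(1+|x'|)^{2+\theta}$. So $Q=o(\va_k)$ by dominated convergence. Dividing by $\va_k$, we find that $f$ satisfies \eqref{eq:lin}. This contradicts Lemma \ref{lem:liou}.

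\smallskip
\emph{Step 2. The mean curvature.} Let $p=2$. For small $\mu$ put $R=1/(8\mu)$ and
\[
m_\mu=\int_{\R^{n-1}}\eta(x'/R)^2D^{2-n},\qquad\kappa_\mu(x)=\frac{\mu^{n-3}\eta(8x)^2}{m_\mu(\mu^2+|x|^2)^{n-2}} .
\]
As $\mu\to0$, $m_\mu$ has a positive limit if $n\ge4$, and is comparable to $\log(1/\mu)$ if $n=3$. The restriction of $\kappa_\mu$ to a hyperplane through $0$ has integral one. The functions $|x|^j|\nabla^j\kappa_\mu|$, $j\le2$, have bounded integrals on such a hyperplane, and tend to zero uniformly away from $0$.

Let $z\in\Sigma\cap B_{1/4}$; all errors below are uniform in $z$. In coordinates with $z=0$ and $\nu(z)=-e_n$, the boundary is the graph of a function $\psi$ with $|\nabla\psi|\le\min\{C|x'|^{3/4},1/8\}$ on $B'_{1/8}$. Apply Lemma \ref{lem:basic} to $\om/\mu$. Here $\delta^\pm=\mu m_\mu(A^\pm+o(1))$, and
\[
Q+R^{2-n}\le C\mu^{3/2}\int_1^Rr^{5/2-n}\,\ud r+C\mu^{n-2}=o(\mu m_\mu).
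\]
Define
\[
h_\mu(z)=\frac1{n-1}\int_{\R^{n-1}}\psi(x')\,\Delta'\kappa_\mu(x',0)\,\ud x'.
\]
By the definition of $K$, we have $\int_{B_R}\chi K=\frac{\mu m_\mu}{2(n-2)}h_\mu(z)+O(R^{2-n})$. So the lemma gives
\be\label{eq:hmu}
\pm h_\mu(z)\le\frac{2A^\pm}{(n-2)S}+o(1).
\ee

Let $\Pi_x$ be the orthogonal projection onto the tangent plane at $x$. For $x=(x',\psi(x'))$,
\[
|x|=|x'|+O(|x'|^{5/2}),\quad\Pi_xx=(x',x'\cdot\nabla\psi)+O(|x'|^{5/2}),\quad\ud\sigma=(1+O(|x'|^{3/2}))\,\ud x'.
\]
Since $\kappa_\mu$ is radial, these expansions give
\be\label{eq:two}
\begin{split}
\int\Pi_x\nabla\kappa_\mu(x-z)\,\ud\sigma(x)&=(n-1)h_\mu(z)\nu(z)+o(1),\\
\Pi_z\int\nabla\kappa_\mu(x-z)\,\ud\sigma(x)&=o(1).
\end{split}
\ee
Indeed, the horizontal main terms vanish by symmetry. The errors are integrals of $|x'|^{1/2}$ against kernels of bounded mass which concentrate at $0$.

Take $X\in C^1_c(B_{1/8};\R^n)$. Multiply the first identity in \eqref{eq:two} by $X(z)$ and integrate. Using the second identity with $x$ and $z$ exchanged, we obtain
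\[
(n-1)\int h_\mu X\cdot\nu\,\ud\sigma=\iint\big(X(z)-X(x)\big)\cdot\Pi_x\nabla\kappa_\mu(x-z)\,\ud\sigma(z)\,\ud\sigma(x)+o(1).
\]
The inner integral converges uniformly to $\operatorname{div}_\Sigma X(x)$, because $-\int_{\R^{n-1}}x_i\pa_j\kappa_\mu=\delta_{ij}$ for $i,j<n$. So any weak-$*$ limit $h$ of $h_\mu$ satisfies \eqref{eq:h}, and \eqref{eq:hmu} gives \eqref{eq:hbound}. \qed

\section{Energy estimates and proof of Theorem \ref{thm:main}}

For the converse implications we need two local statements. From now on constants may depend on $\om$.

\begin{prop}\label{prop:suff}
Let $\om$ be a bounded $C^{1,\gamma}$ domain if $p>2$, and a bounded $C^1$ domain with bounded mean curvature if $p=2$. Then there are $\rho,A>0$ such that the inequalities in \eqref{eq:T} hold for all $u\in C^1_c(B_\rho(x))$, $x\in\Sigma$.
\end{prop}

\begin{prop}\label{prop:vca}
If $\om$ is a bounded vanishing chord-arc domain, then
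\[
\lim_{r\to0}\sup_{x\in\Sigma}S(\om,B_r(x))\le S.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In (i) and (ii), necessity and the bound on $h$ follow from Theorem \ref{thm:rigid} and Proposition \ref{prop:sharp}, by scaling.

For sufficiency, note that $\Sigma$ is $C^{1,\theta}$ in both cases. Indeed, a $C^1$ graph of bounded mean curvature is locally in $W^{2,s}$ for all $s<\infty$, by difference quotients and $L^s$ estimates \cite{GT}. Fix one sign. We may replace $u$ by the function of least energy in $\om^\pm$ with the same trace, vanishing at infinity. This function is harmonic.

Choose finitely many smooth functions with $\sum_{i\ge0}\eta_i^2=1$. We require that $\eta_0$ vanish near $\Sigma$ and equal $1$ outside a ball $B_R$, and that each other $\eta_i$ be supported in a ball as in Proposition \ref{prop:suff}. That proposition extends to $H^1$ functions by density, so
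\[
\|u\|_q^2\le\sum_{i\ge1}\|\eta_iu\|_q^2\le S\int_{\om^\pm}|\nabla u|^2+C\int_{\om^\pm\cap B_R}u^2+C\|u\|_p^2 .
\]
Let $G\ge0$ solve $-\Delta G=1_{B_R}$ in $\om^\pm$ and vanish on $\Sigma$ and at infinity. Its gradient is bounded, by the $C^{1,\theta}$ boundary estimates \cite[Section 8.11]{GT}. Since $u$ is harmonic,
\[
\int_{\om^\pm\cap B_R}u^2=\int u^2|\nabla G|\,\ud\sigma-2\int_{\om^\pm}G|\nabla u|^2\le C\|u\|_p^2 .
\]
This proves \eqref{eq:T}.

In (iii), sufficiency is Proposition \ref{prop:vca}. For necessity, let $\om_k=(\om-x_k)/r_k$. By Lemma \ref{lem:cpt} and Theorem \ref{thm:rigid}, we may assume $\om_k\to\R^n_+$. For fixed $R$, the last assertion of Lemma \ref{lem:cpt} gives \eqref{eq:cone} for large $k$. In Lemma \ref{lem:basic}, the quantities $\delta^\pm$, $Q$ and $\int\chi K$ tend to zero. Hence
\[
\limsup_k\int(u^+)^q(1+\nu_n)\,\ud\sigma_k\le CR^{2-n}.
\]
As $R$ is arbitrary, $(1+\nu_n)\sigma_k\to0$ on compact sets. On the other hand, $-\nu_n\sigma_k=\pa_n1_{\om_k}$ converges weakly to the area measure of $\pa\R^n_+$. So does $\sigma_k$.
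\end{proof}

\subsection{Proof of Proposition \ref{prop:suff}}

We use the following stability form of \eqref{eq:half}. There is $c_0>0$ such that for each $v\in\mathcal D^{1,2}(\R^n_+)$ one can find $V=a\lda^{(n-2)/2}|x-(\xi,-\lda)|^{2-n}$, with $a\in\R$, $\xi\in\R^{n-1}$ and $\lda>0$, satisfying
\be\label{eq:BE}
\mathcal J(v):=\int_{\R^n_+}|\nabla v|^2-\frac1S\|v\|^2_{L^q(\pa\R^n_+)}\ge c_0\int_{\R^n_+}|\nabla(v-V)|^2 .
\ee
For harmonic $v$ this is the theorem of Chen--Frank--Weth \cite[Theorem 1]{CFW} for $\dot H^{1/2}(\R^{n-1})$. The general case follows because harmonic functions are orthogonal to functions with zero trace.

We treat $\om^+$; the other side is identical. If the proposition fails, there are functions $u_k$, supported in balls of radius $\rho_k\to0$ centered on $\Sigma$, such that
\be\label{eq:contra}
\|u_k\|_q=1,\qquad S\int_\om|\nabla u_k|^2+k\|u_k\|_p^2<1 .
\ee
Among the closed balls centered on $\Sigma$ which carry at least half of the measure $|u_k|^q\sigma$, take a smallest one. Use coordinates in which its center is $0$ and $\nu(0)=-e_n$, and drop the index $k$. In a ball of fixed size, $\om=\{x_n>\phi(x')\}$ with $|\nabla\phi|\le C|x'|^\theta$. Set $v(x)=u(x',x_n+\phi(x'))$ on $\R^n_+$.

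Let $\zeta(x')$ be a cut-off function, supported in $B'_{\rho_0}$ and equal to $1$ on $B'_{\rho_0/2}$, where $\rho_0$ is small and fixed. Put $b=\zeta\nabla\phi$. For large $k$ we have $b=\nabla\phi$ on the support of $v$. Changing variables in \eqref{eq:contra} gives
\be\label{eq:J}
\mathcal J(v)+\frac kS\|u\|_p^2\le2\int_{\R^n_+}\pa_nv\;b\cdot\nabla'v+C\int_{\pa\R^n_+}|b|^2|v|^q .
\ee
The right side tends to zero. By \eqref{eq:BE}, $v=V+w$ with $\|\nabla w\|_{L^2}\to0$. The coefficient $|a|$ stays between two positive constants, and $\lda\to0$.

A ball of radius $C\lda$ centered at $(\xi,\phi(\xi))$ carries more than $3/4$ of $|u|^q\sigma$. The smallest ball chosen above must therefore meet it, and has radius at most $C\lda$. Hence $|\xi|\le C\lda$. It follows that
\be\label{eq:Vb}
\int_0^\infty|\nabla V|^2\,\ud x_n+|V(x',0)|^q\le C\lda^{n-2}(\lda+|x'|)^{3-2n}.
\ee
On $\xi+B'_\lda$, the $L^p$ norm of $V$ is at least $c\lda^{\gamma/2}$, while that of $w$ is $o(\lda^{\gamma/2})$ by H\"older's inequality. So
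\be\label{eq:low}
\|u\|_p^2\ge c\lda^\gamma .
\ee

Insert $v=V+w$ in \eqref{eq:J} and use Young's inequality. If $\rho_0$ is small, we obtain
\be\label{eq:abs}
\frac{c_0}2\|\nabla w\|^2_{L^2}+\frac kS\|u\|_p^2\le2\int_{\R^n_+}\pa_nV\,b\cdot\nabla'V+C\int_{\R^n_+}|b|^2|\nabla V|^2+C\int_{\pa\R^n_+}|b|^2|V|^q .
\ee
If $p>2$, then $\theta=\gamma<1$, and the right side is at most $C\lda^\gamma$ by \eqref{eq:Vb}. This contradicts \eqref{eq:low} for large $k$.

Let $p=2$. Now $|b|^2\le C|x'|^{3/2}$, so the last two terms of \eqref{eq:abs} are at most $C\lda$. For the first term, a direct computation gives
\[
\int_0^\infty\pa_nV\,\nabla'V\,\ud x_n=-\frac{n-2}{4(n-1)}\nabla'\big(V(x',0)^2\big).
\]
Since the mean curvature is bounded,
\[
\Big|\int_{\R^{n-1}}\frac{\nabla\phi\cdot\nabla'(\zeta V^2)}{\sqrt{1+|\nabla\phi|^2}}\Big|\le C\int_{B'_{\rho_0}}V^2 .
\]
We have $|\nabla\phi|^3\le C|x'|$ and $|x'||\nabla'V^2|\le CV^2$, so the square root can be removed. The terms containing $\nabla\zeta$ are $O(\lda^{n-2})$. Thus the first term on the right of \eqref{eq:abs} is at most
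\[
C\int_{B'_{\rho_0}}V^2+C(\rho_0)\lda\le C\|u\|_2^2+C\rho_0\|\nabla w\|_{L^2}^2+C(\rho_0)\lda,
\]
with $C$ independent of $\rho_0$. For small $\rho_0$ we conclude that $(k/S-C)\|u\|_2^2\le C(\rho_0)\lda$. This again contradicts \eqref{eq:low}. \qed

\subsection{Proof of Proposition \ref{prop:vca}}

Again we treat $\om^+$. The definition gives $\sigma(B_r(x))\le Cr^{n-1}$ for all balls, and $|\om^\pm\cap B_r(x)|\ge cr^n$ for $x\in\Sigma$ and small $r$. As in Lemma \ref{lem:cpt}, the boundaries of convergent blow-ups accumulate only on the limiting hyperplane.

\smallskip
\emph{Step 1. A refined trace inequality.} For $x\in\Sigma$, let $e(x,r)$ be the unit vector in the direction of $\int_{\om\cap B_r(x)}(y-x)\,\ud y$, and put $B(x,r)=B_{r/4}(x+\frac r2e(x,r))$. There is $r_0>0$ such that, for $r\le r_0$, the ball $B(x,r)$ lies in $\om$ at distance at least $r/8$ from $\Sigma$, and $|B(x,r)\cap B(x,r')|\ge cr^n$ for $r/2\le r'\le r$.

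Let $u\in C^1_c$ be supported in a ball of radius less than $r_0/8$ centered on $\Sigma$. Let $a(x,r)$ be its mean on $B(x,r)$, so that $a(x,r_0)=0$. Put
\[
f=|\nabla u|1_\om,\qquad \mathcal If(x)=\int\frac{f(y)\,\ud y}{|x-y|^{n-3/4}},\qquad\Lambda(u)=\sup_{x\in\Sigma,\,r\le r_0}r^{\frac{n-2}2}|a(x,r)|.
\]
The Poincar\'e inequality gives $|a(x,r)-a(x,r')|\le Cr^{1-n}\int_{B_r(x)}f$ for $r/2\le r'\le r$. Summing over larger scales, and over smaller scales, we get
\be\label{eq:chain}
\Lambda(u)\le C\|f\|_{L^2},\qquad|u(x)-a(x,r)|\le Cr^{1/4}\,\mathcal If(x).
\ee
Let $s=\frac{2(n-1)}{n-3/2}>2$. By Adams' trace theorem \cite[Theorem 7.2.2]{AH}, the growth bound on $\sigma$ implies $\|\mathcal If\|_s\le C\|f\|_{L^2}$. Following Hedberg, we optimize in $r$ the bound $|u|\le\Lambda(u)r^{1-n/2}+Cr^{1/4}\mathcal If$, which holds for all $r>0$. This gives $|u|^q\le C\Lambda(u)^{q-s}(\mathcal If)^s$, and so
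\be\label{eq:ref}
\|u\|_q^q\le C\Lambda(u)^{q-s}\|f\|_{L^2}^s .
\ee

\emph{Step 2. Concentration.} Let $S_*$ be the limit, as $\rho\to0$, of the best trace constant on $\om$ for functions supported in balls of radius $\rho$ centered on $\Sigma$. It is finite by \eqref{eq:chain} and \eqref{eq:ref}, and we may assume $S_*>0$. Choose $u_k$ with shrinking supports, $\|u_k\|_q=1$ and $\int_\om|\nabla u_k|^2\to1/S_*$. By \eqref{eq:ref}, there are $x_k\in\Sigma$ and $r_k$ with $r_k^{(n-2)/2}|a_k(x_k,r_k)|\ge c$. Since $B(x_k,r_k)$ meets the support of $u_k$, we have $r_k\to0$.

Put $v_k(y)=r_k^{(n-2)/2}u_k(x_k+r_ky)$ and $\om_k=(\om-x_k)/r_k$. We may assume that $\om_k\to\R^n_+$, with convergence of perimeter measures, and that $v_k\rightharpoonup v\ne0$ in $H^1_{loc}(\R^n_+)$. We have $\nabla v\in L^2$. By \eqref{eq:chain}, the means of $v$ on the balls $B_{r/4}(re_n/2)$ tend to zero as $r\to\infty$. So $v\in\mathcal D^{1,2}(\R^n_+)$.

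Given $\va>0$, choose $\varphi\in C^1_c(\R^n)$ with $\|\nabla(v-\varphi)\|_{L^2(\R^n_+)}\le\va$. By \eqref{eq:chain}, $v_k$ differs from its means at scale $r$ by at most $Cr^{1/4}$ in $L^s(\sigma_k)$, and the same holds for $v$. For fixed $r$ these means converge locally uniformly. Therefore
\[
\lim_k\int|\varphi|^{q-1}|v_k-\varphi|\,\ud\sigma_k=\int_{\pa\R^n_+}|\varphi|^{q-1}|v-\varphi|\le C\va .
\]
By H\"older's inequality, $\limsup_k\int|\varphi||v_k-\varphi|^{q-1}\ud\sigma_k\le C\va^{1/(q-1)}$. Put $m=\int_{\pa\R^n_+}|v|^q$ and $E=\int_{\R^n_+}|\nabla v|^2>0$. As $k\to\infty$ and then $\va\to0$,
\[
\int|v_k-\varphi|^q\,\ud\sigma_k\to1-m,\qquad\int_{\om_k}|\nabla(v_k-\varphi)|^2\to\frac1{S_*}-E .
\]
In the original scale, the functions $v_k-\varphi$ also have shrinking supports. So $(1-m)^{2/q}\le1-S_*E$. With \eqref{eq:half} we conclude that
\[
S_*E\le1-(1-m)^{2/q}\le m^{2/q}\le SE .
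\]
Hence $S_*\le S$. \qed

\section{Proof of Theorem \ref{thm:riem}}

After multiplying $g$ by a large constant, we may assume that $A\le1$, that the injectivity radius is large, and that $g_{ij}=\delta_{ij}+O(|x|^2)$ and $\pa g_{ij}=O(|x|)$ in normal coordinates at every point. Lemmas \ref{lem:dens}--\ref{lem:cpt} and Proposition \ref{prop:vca} only use that $g$ is locally comparable to the Euclidean metric and converges to it under blow-up. The blow-up limits are subsets of $\R^n$, so Theorem \ref{thm:rigid}(i) applies to them. The remaining arguments are carried out in normal coordinates at their base points. The metric enters in four places.

\smallskip
1) \emph{The uses of Lemma \ref{lem:basic}.} Passing to Euclidean integrals adds to $\delta^\pm$ at most $C\int d^2|\nabla u^\pm|^2\ud x+C\int d^2(u^\pm)^q\ud\sigma$, where $d$ is the unscaled distance to the base point. This is $O(r_k)=O(\va_k^2)$ in Section \ref{sec:eps}, and $O(t_k)=o(\va_k)$ in Step 1 of Section \ref{sec:sharp}. In Step 2 it is at most $C\mu^2\int_1^Rr^{3-n}\ud r=o(\mu m_\mu)$.

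2) \emph{Comparison of base points.} We define $\beta(x,r)$ in normal coordinates at $x$, and compare normals by parallel transport. The transition map between normal coordinates at two points at distance $\rho$ differs from a rigid motion by $O(\rho^3)$ on $B_{4\rho}$, and its derivative by $O(\rho^2)$. So \eqref{eq:whit} is unchanged. In Step 1 of Section \ref{sec:sharp}, the bound for $|\nabla\phi_k(a)-\nabla\phi_k(b)|$ acquires the term $Ct_k|a-b|\le Ct_k^\theta|a-b|^\theta$, which is absorbed.

3) \emph{The first variation.} In \eqref{eq:two} and the following identity, $\kappa_\mu$ is evaluated at the distance $d$ between $x$ and $z$, and vectors are moved between these points by parallel transport. The new errors are bounded by $C\int d^2|\nabla\kappa_\mu|\,\ud\sigma=o(1)$.

4) \emph{Proposition \ref{prop:suff}.} The right side of \eqref{eq:J} acquires the terms
\[
C\int_{\R^n_+\cap B_{\rho_0}}|x|^2|\nabla v|^2+C\int_{B'_{\rho_0}}|x'|^2|v|^q\le C\lda+C\rho_0^2\|\nabla w\|^2_{L^2}.
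\]
The mean curvature equation, tested with $\zeta V^2$, acquires an error at most $C\int(|x'|^2|\nabla'(\zeta V^2)|+\zeta V^2)$. Both are of the kind already estimated there.

\smallskip
Thus Theorem \ref{thm:main} and Proposition \ref{prop:sharp} hold on $M$.

Suppose now that \eqref{eq:JX2} holds. Since $q'<2$, it implies \eqref{eq:T} with $p=2$. So $\Sigma$ is a $C^{1,3/4}$ hypersurface with bounded mean curvature $h$. Fix $z\in\Sigma$. For functions supported in $B_\rho(z)$, H\"older's inequality shows that \eqref{eq:T} holds with $p=2$ and
\[
A^\pm=\pm\tfrac{(n-2)S}{2}\,\bar h(z)+o(1)\qquad(\rho\to0).
\]
By \eqref{eq:hbound} and scaling, the essential supremum of $|h-\bar h|$ on small neighborhoods of $z$ tends to zero. Hence $h=\bar h$, and $\Sigma$ is smooth by elliptic regularity.

Conversely, let $\Sigma$ be smooth with mean curvature $\bar h$. Apply the inequality \eqref{eq:JX} of \cite[Theorem 1.2]{JX} to each component of $\om^\pm$ and add the results. This gives \eqref{eq:JX2}. \qed

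\end{document}
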